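\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\pol}{\mathsf{p}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ee}{{\rm e}}

\begin{document}

\title[A Kreiss theorem on the half-space]{Stability of finite difference schemes\\
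for initial boundary value problems:\\
A Kreiss theorem on the half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we prove that a constant coefficient finite difference scheme on a half-space satisfies the $\ell^2$ semigroup estimate if and only if it satisfies the Kreiss resolvent condition. The result holds for systems, explicit or implicit, in any space dimension, with any number of time levels and arbitrary local boundary conditions. If the Kreiss constant is $K$, the evolution operator is similar to a contraction with condition number $O(K^2\sqrt{\log 2K})$, uniformly in the coefficients. This order is optimal, already for the norms of the powers. It follows that strong (GKS) stability implies the semigroup estimate with no structural assumption, and that scalar schemes that are stable on the whole space remain stable under Dirichlet boundary conditions.
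\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

\subsection{Introduction}

Let $T$ be the operator that advances a numerical scheme by one time step. The scheme satisfies a \emph{semigroup estimate} if the powers of $T$ are bounded. What the Laplace transform gives access to is rather the \emph{resolvent estimate}
\begin{equation}
\label{eq:kreiss}
K(T):=\sup_{|z|>1}\,(|z|-1)\,\|(z-T)^{-1}\|<+\infty\,.
\end{equation}
For $N\times N$ matrices, the Kreiss matrix theorem \cite{kreiss} says that these two properties are equivalent, and equivalent to similarity to a contraction, with uniform constants; moreover $\|T^n\|\le\ee\,N\,K(T)$, see \cite{LT,spijker}. This settles the stability of schemes on the whole space. For general operators on a Hilbert space, \eqref{eq:kreiss} does not imply power boundedness \cite{SW}. Schemes with a boundary lie in between. Their standard stability notion, the strong stability of \cite{gks}, is a strengthened form of \eqref{eq:kreiss}. Two questions go back to {\sc Trefethen} \cite{trefethen} and to {\sc Kreiss} and {\sc Wu} \cite{KW}: does strong stability imply the semigroup estimate, and how far can it be weakened?

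The first question was answered for classes of schemes with two time levels in \cite{wu,CG}. For multistep discretizations of the transport equation with Dirichlet conditions, {\sc Boutin} and {\sc Coulombel} \cite{BC} used a boundary layer expansion to obtain
\begin{equation}
\label{eq:BC}
\sup_{n\Delta t\le t}\,\sum_{j\ge0}\Delta x\,|u_j^n|^2\le C\,\Big(\|u_0\|^2_{L^2}+\Delta t^{1-3\mu}\,\ee^{2\,t\,\Delta t^\mu}\,\|u_0\|_{H^2}^2\Big)\,,\quad\mu\in[0,1/3]\,,
\end{equation}
for compatible $H^2$ data, under a condition that excludes the leap-frog scheme. Trace estimates with nonzero initial data were proved in \cite{Cou1} for non-glancing schemes. The best results we know for multistep schemes are those of {\sc Coulombel} \cite{Cou2,Cou3}. They derive the semigroup estimate from strong stability for \emph{scalar} schemes with a noncharacteristic boundary, when the roots of the dispersion relation are simple or cross smoothly at finitely many points. On the second question, {\sc Coulombel} and {\sc Faye} \cite{CF} proved power boundedness for scalar, dissipative, one-dimensional schemes with two time levels in the presence of simple isolated eigenvalues on the unit circle. Polynomial bounds in terms of a related resolvent constant are given in \cite{rastogi} for two explicit families of operators.

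In this article, we answer both questions by showing that the Kreiss matrix theorem holds on a half-space: the necessary condition \eqref{eq:kreiss} is sufficient. Glancing modes, crossing modes, characteristic boundaries and eigenvalues embedded in the essential spectrum are all allowed. The dependence on $K(T)$ is no longer linear, and we determine its exact order.

\subsection{Notations}

We write $\DD$ for the open unit disk, $\Sone$ for its boundary, and $\UU:=\{|z|>1\}$. We fix integers $d,N,k,p\ge1$ and $r\ge0$. The grid is $\mathcal G:=\NN\times\ZZ^{d-1}$, with $0\in\NN$. A \emph{difference operator} on $\ell^2(\mathcal G;\CC^N)$ is an operator of the form
\[
(Q\,u)_j=\sum_{|\ell|_\infty\le p\,,\ j+\ell\in\mathcal G}a_\ell(j_1)\,u_{j+\ell}\,,
\]
where the complex $N\times N$ matrices $a_\ell(j_1)$ do not depend on $j_1$ for $j_1\ge r$. The rows $j_1<r$ encode the boundary conditions. Given difference operators $Q_0,\dots,Q_k$, we consider the scheme
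\begin{equation}
\label{eq:scheme}
\sum_{\sigma=0}^kQ_\sigma\,u^{n+\sigma}=F^{n+k}+g^{n+k}\,,\quad n\ge0\,,
\end{equation}
with initial data $u^0,\dots,u^{k-1}$. The interior source $F^n$ is supported in $\{j_1\ge r\}$ and the boundary source $g^n$ in $\{j_1<r\}$. The ratios of the time and space steps are fixed, so the steps scale out of all estimates and we use unweighted $\ell^2$ norms. Our only standing assumption is that the scheme is well defined.

\begin{assumption}[Solvability]
\label{as:solv}
The operator $Q_k$ is invertible on $\ell^2(\mathcal G;\CC^N)$.
\end{assumption}

The vector $U^n:=(u^n,\dots,u^{n+k-1})$ satisfies $U^{n+1}=T\,U^n+\mathcal B\,(F^{n+k}+g^{n+k})$, where
\[
T(U_0,\dots,U_{k-1}):=\Big(U_1,\dots,U_{k-1},-Q_k^{-1}\sum_{\sigma<k}Q_\sigma U_\sigma\Big)\,,\quad\mathcal B\,v:=(0,\dots,0,Q_k^{-1}v)\,.
\]
We set $R(z):=(z-T)^{-1}$ and $P(z):=\sum_{\sigma=0}^kz^\sigma Q_\sigma$. The equation $(z-T)\,U=V$ is equivalent to
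\begin{equation}
\label{eq:companion}
P(z)\,U_0=\sum_{0\le\nu<\sigma\le k}z^{\sigma-1-\nu}Q_\sigma V_\nu\,,\qquad U_\sigma=z^\sigma U_0-\sum_{\nu<\sigma}z^{\sigma-1-\nu}V_\nu\,.
\end{equation}
In particular $R(z)\,\mathcal B=(z^\sigma P(z)^{-1})_{0\le\sigma<k}$. Condition \eqref{eq:kreiss} includes the requirement that $T$ has no spectrum in $\UU$. By the maximum principle for $z\,R(z)$, restricting the supremum to $|z|\le2$ then changes it by a factor at most $2$. Letting $z\to\infty$ shows that $K(T)\ge1$.

We fix $q\ge1$ and let $\Gamma u$ denote the restriction of $u$ to $\{j_1<q\}$.

\begin{definition}[Strong stability \cite{gks}]
The scheme \eqref{eq:scheme} is strongly stable if there exists $C$ such that, for all $\gamma>0$, the solutions with zero initial data satisfy $\mathcal E_\gamma\le C\,\mathcal S_\gamma$, where
\[
\mathcal E_\gamma:=\sum_{n\ge0}\ee^{-2\gamma n}\Big(\frac\gamma{1+\gamma}\,\|u^n\|^2+\|\Gamma u^n\|^2\Big)\,,\quad
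\mathcal S_\gamma:=\sum_{n\ge k}\ee^{-2\gamma n}\Big(\frac{1+\gamma}\gamma\,\|F^n\|^2+\|g^n\|^2\Big)\,.
\]
\end{definition}

\subsection{Main result}

\begin{theorem}[Semigroup estimate]
\label{thm:main}
Under Assumption~\ref{as:solv}, the following are equivalent:
\begin{enumerate}
\item[(i)] $\sup_{n\ge0}\|T^n\|<+\infty$;
\item[(ii)] $P(z)$ is invertible for all $z\in\UU$, and $\sup_{z\in\UU}(|z|-1)\,\|P(z)^{-1}\|<+\infty$;
\item[(iii)] $K:=K(T)<+\infty$;
\item[(iv)] there is an invertible operator $S$ such that $\|S\,T\,S^{-1}\|\le1$.
\end{enumerate}
When they hold, $S$ can be chosen so that
\begin{equation}
\label{eq:main}
\sup_{n\ge0}\,\|T^n\|\le\|S\|\,\|S^{-1}\|\le C\,K^2\sqrt{\log2K}\,,
\end{equation}
where $C$ depends only on $N,k,p,r$. Conversely, there are explicit schemes with $N=4$, $d=k=p=r=1$ and $K$ arbitrarily large, such that $\sup_n\|T^n\|\ge c\,K^2\sqrt{\log2K}$ with an absolute constant $c>0$.
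\end{theorem}

By (iv), every stable scheme has a nonincreasing energy $\|S\,U^n\|^2$. We do not claim that this energy is local, and our proof does not give an explicit value of $C$.

The first consequence is the estimate of \cite{Cou2,Cou3}, for systems and without any structural assumption.

\begin{theorem}[Strongly stable schemes]
\label{thm:gks}
Let Assumption~\ref{as:solv} hold and let \eqref{eq:scheme} be strongly stable. Then $T$ is power bounded, and there exists $C$ such that for all $\gamma>0$ and all data,
\[
\sup_{n\ge0}\,\ee^{-2\gamma n}\,\|u^n\|^2+\mathcal E_\gamma\le C\,\Big(\sum_{\sigma=0}^{k-1}\|u^\sigma\|^2+\mathcal S_\gamma\Big)\,.
\]
\end{theorem}

The second consequence concerns homogeneous Dirichlet conditions. They correspond to $r=0$: the interior scheme is applied at every point of $\mathcal G$, with $u=0$ outside $\mathcal G$.

\begin{theorem}[Dirichlet conditions]
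\label{thm:dirichlet}
Let $N=1$, $r=0$, and let Assumption~\ref{as:solv} hold. If the scheme with the same coefficients is $\ell^2$-stable on $\ZZ^d$, then $T$ is power bounded.
\end{theorem}

The schemes of \cite{BC} have $Q_k=I$, and they take this form after their first $k$ steps, up to a shift of the index $j$. Their initial data are cell averages of translates of $u_0$. Thus \eqref{eq:BC} improves to
\[
\sup_{n\ge0}\,\sum_{j\ge0}\Delta x\,|u_j^n|^2\le C\,\|u_0\|^2_{L^2(\RR^+)}\quad\text{for all }u_0\in L^2(\RR^+)\,,
\]
and among the assumptions of \cite{BC} only the stability of the Cauchy problem is needed.

The proof of Theorem~\ref{thm:main} exploits the fact that, in one space dimension, the resolvent is an algebraic object of bounded complexity. This plays the role of the rationality of the resolvent in \cite{LT,spijker}. In Section~\ref{sect2}, we deduce a maximal inequality for the resolvent applied to rational data. In Section~\ref{sect3}, we pass to arbitrary data by a Carleson measure argument, and prove \eqref{eq:main} and Theorem~\ref{thm:gks}. Section~\ref{sect4} contains the proof of Theorem~\ref{thm:dirichlet} and the optimality of \eqref{eq:main}.

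\section{The resolvent on the half-line}
\label{sect2}

\subsection{A class of operators}

We identify $\ell^2(\NN;\CC^N)$ with the Hardy space $H:=H^2(\DD;\CC^N)\subset L^2(\Sone;\CC^N)$ by $u(\zeta)=\sum_ju_j\,\zeta^j$. The orthogonal projection onto $H$ is $\Pi_+$, we set $\Pi_-:=I-\Pi_+$, and $T_Af:=\Pi_+(Af)$ is the Toeplitz operator with symbol $A$. For $\lambda\in\DD$ we set
\[
m_\lambda(\zeta):=\frac{\lambda-\zeta}{1-\bar\lambda\,\zeta}\,.
\]
A Blaschke product of degree $\delta$ is, up to a unimodular factor, a product $B=m_{\lambda_1}\cdots m_{\lambda_\delta}$. With $q_B(\zeta):=\prod_i(1-\bar\lambda_i\zeta)$, the space $\calK_B:=H\ominus B\,H$ consists of the quotients by $q_B$ of the polynomials of degree less than $\delta$. We let $\calR_\delta$ be the union of the spaces $\calK_B$ with $\deg B=\delta$.

\begin{definition}
For $\delta\ge1$, a bounded operator $T$ on $H$ belongs to $\calT_\delta$ if there exist a bounded matrix function $A$ on $\Sone$ (its symbol) and a Blaschke product $B$ of degree $\delta$ such that
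\begin{equation}
\label{eq:class}
\forall\,f\in H\,,\quad T(Bf)=A\,B\,f\,,\quad T^*(Bf)=A^*B\,f\,.
\end{equation}
\end{definition}

In \eqref{eq:class}, $B$ may be replaced by any of its multiples. When $d=1$, a difference operator satisfies \eqref{eq:class} with $B=\zeta^{p+r}$.

\begin{lemma}
\label{lm:class}
Let $T\in\calT_\delta$ and $T'\in\calT_{\delta'}$.
\begin{enumerate}
\item[(i)] The entries of $q_B^2\,B\,A$ are polynomials of degree at most $2\delta$, and $\|A\|_\infty\le\|T\|$. The operator $T-T_A$ and its adjoint vanish on $B\,H$, and $T\,\calR_{\delta'}\subset\calR_{\delta+\delta'}$.
\item[(ii)] We have $T^*\in\calT_\delta$, and $T+T',\,T\,T'\in\calT_{\delta+\delta'}$.
\item[(iii)] If $T$ is invertible, then $A$ is invertible on $\Sone$ and $T^{-1}\in\calT_{4N\delta}$, with symbol $A^{-1}$. One may use for $T^{-1}$ any Blaschke product that vanishes, with multiplicity, at the zeros in $\DD$ of $\det(BA)\,\det(BA^*)$.
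\end{enumerate}
\end{lemma}

\begin{proof}
Taking $f$ constant in \eqref{eq:class} shows that $BA$ and $BA^*$ are bounded holomorphic functions. The columns of $BA$ are therefore orthogonal to $\zeta B^2H$, which gives the form of $A$. The statement on $T-T_A$ follows from \eqref{eq:class}. If $f\in\calK_{B'}$ and $h\in H$, then $\langle Tf,BB'h\rangle=\langle f,B'(BA^*)h\rangle=0$, so $Tf\in\calK_{BB'}$. Next, $\|Af\|=\|T(Bf)\|$ for $f\in H$, and $\bigcup_n\zeta^{-n}H$ is dense in $L^2$. Hence $\|A\|_\infty\le\|T\|$, and $A$ is bounded below if $T$ is invertible.

Point (ii) holds with the product of the two Blaschke products. For (iii), each determinant has at most $2N\delta$ zeros in $\DD$. If $B'$ is as stated, then $A^{-1}B'f=B\,(BA)^{-1}B'f$ belongs to $B\,H$, so $T$ maps it to $B'f$. The same holds for $T^*$.
\end{proof}

Until the end of subsection~\ref{sub:calculus}, we fix $N$ and $\delta$, we set $D:=4N\delta$, and $C,c$ denote positive constants that depend only on $N$ and $\delta$.

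We call a set or a function \emph{tame} if it (or its graph) is a Boolean combination of at most $C$ real polynomial inequalities of degree at most $C$. The coefficients of the polynomials are arbitrary, and complex variables count as pairs of real variables. By the Tarski--Seidenberg theorem, whatever is defined from tame objects by a first order formula of bounded length is tame. We use the following standard facts, see \cite{BCR,YC}.
\begin{itemize}
\item[(F1)] A tame set has at most $C$ connected components. A tame function $f$ on a circle has total variation at most $C\sup|f|$.
\item[(F2)] A tame real function $f$ on an interval satisfies $\mathsf P(s,f(s))=0$ for a nonzero polynomial $\mathsf P$ of degree at most $C$.
\item[(F3)] A tame subset of $\CC$ of dimension at most $1$ has length at most $C\,t$ in every disk of radius $t$.
\item[(F4)] A semialgebraic real function on $[1,+\infty)$ has at most polynomial growth at infinity.
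\end{itemize}

An element of $\calR_\delta$ is described by finitely many parameters: the zeros of $B$ and the coefficients of its numerator. So is $T\in\calT_\delta$: the zeros of $B$, the coefficients of $q_B^2BA$, and the matrix of $T-T_A$ in the basis $\zeta^i\mathbf e_\alpha/q_B$ of $\calK_B$, where $(\mathbf e_\alpha)$ is the canonical basis of $\CC^N$. Every value of these parameters, with the zeros in $\DD$, defines an element of $\calT_\delta$.

\begin{lemma}
\label{lm:tame}
On vectors and operators of bounded degree, the inner product, the map $(T,f)\mapsto Tf$, the algebraic operations, the inverse, the operator norm and the Kreiss constant are semialgebraic in the parameters.
\end{lemma}

\begin{proof}
The mean over $\Sone$ of a rational function of bounded degree without pole on $\Sone$ is a semialgebraic function of its coefficients. Indeed, once the multiplicities of the poles and their positions relative to $\Sone$ are fixed, the residue theorem expresses it rationally in terms of the poles and the coefficients. Hence $\langle f,h\rangle$ and $\langle Tf,h\rangle$ are semialgebraic. Since $\calR_1$ spans a dense subspace of $H$, identities between vectors or between operators can be tested on $\calR_1$. The degree bounds of Lemma~\ref{lm:class} then give first order definitions of $Tf$, $T^*$, $T+T'$, $TT'$, of invertibility and of $T^{-1}$. Finally, $\|T\|\le t$ if and only if $s-T^*T$ is invertible for all $s>t^2$.
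\end{proof}

In particular, for $T\in\calT_\delta$ and $\varphi\in\calR_D$, functions such as $z\mapsto\|R(z)\varphi\|$ or $z\mapsto(R(z)\varphi)(\zeta)$ are tame.

\subsection{Preliminary results}

The \emph{logarithmic length} of an interval with endpoints $0<a\le b$ is $\log(b/a)$.

\begin{lemma}
\label{lm:monomial}
Let $f$ be a tame real function on an interval $I\subset(0,+\infty)$.
\begin{enumerate}
\item[(i)] The interval $I$ is a union of at most $C$ intervals, each of which has logarithmic length at most $C$, or is such that $f=0$ on it, or is such that
\[
\varepsilon\,s^\alpha\le|f(s)|\le C\,\varepsilon\,s^\alpha
\]
on it, with some $\varepsilon>0$, and $\alpha=0$ or $|\alpha|\ge c$.
\item[(ii)] If $f$ is $\mathcal C^1$ and $|s\,f'(s)|\le1$, then $|f(s)-f(t)|\le C$ for all $s,t\in I$.
\end{enumerate}
\end{lemma}

We call \emph{flat} the intervals of the third kind with $\alpha=0$. On all the others, we have $\int|f|\dd s/s\le C\sup|f|$.

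\begin{proof}
Write (F2) as $\sum c_{ij}\,s^if(s)^j=0$. Where $f\neq0$, the ratio of the moduli of the two largest terms lies in $[1,C]$. For each pair of terms, this happens on a tame set, hence on at most $C$ intervals. If the two terms contain the same power of $f$, these intervals have bounded logarithmic length. Otherwise they are of the third kind. This proves (i).

For (ii), we apply (i) to $s\,f'(s)$. It suffices to bound $L$ when $\varepsilon\le|s\,f'(s)|\le C\varepsilon$ on $[a,a\,\ee^L]$. There $f'$ has constant sign, so $|f(a\,\ee^x)-f(a)|$ is comparable to $\varepsilon\,x$. Let us apply (i) to $f-f(a)$. The range $1\le x\le L$ is covered by at most $C$ intervals $[x_1,x_2]$ that satisfy $x_2-x_1\le C$ or $|\alpha\,(x_2-x_1)-\log(x_2/x_1)|\le C$. Since $x_1\ge1$, both cases give $x_2\le C\,x_1$. Hence $L\le C$.
\end{proof}

We turn to holomorphic functions. We say that $h$ has \emph{bounded valence} if it is constant or takes each value at most $C$ times.

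\begin{lemma}
\label{lm:algebraic}
\begin{enumerate}
\item[(i)] Let $h$ be holomorphic and tame on $\UU$. Every holomorphic continuation of $h$ to a connected open set has bounded valence. There is a set $E$ of at most $C$ points such that, for every disk $\Delta$ that meets $\UU$ and avoids $E$, $h$ extends holomorphically from $\Delta\cap\UU$ to $\Delta$.
\item[(ii)] Let $h$ be holomorphic on $\DD$ with bounded valence, let $t\le1-c$, and let $I\subset\{|w|\le t\}$ be a segment of length at least $c$. Then $\sup_{|w|\le t}|h|\le C\sup_I|h|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply (F2) to the real and imaginary parts of $h$ on $(1,+\infty)$ and take a resultant. This gives a nonzero polynomial $\mathsf P$ of bounded degree with $\mathsf P(z,h(z))=0$ on $(1,+\infty)$, hence on $\UU$ and for every continuation. We may assume that $\mathsf P$ is irreducible. If $h$ is not constant, no polynomial $\mathsf P(\cdot,w)$ vanishes identically, which bounds the valence. We let $E$ be the set of zeros of the leading coefficient and of the discriminant of $\mathsf P(z,\cdot)$. The monodromy theorem gives the extension, as $\Delta\cap\UU$ is connected.

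For (ii), we use Cartwright's theorem \cite[Chapter 2]{hayman}: if $h=\sum h_nw^n$ takes each value at most $\nu$ times in $\DD$, then $|h(w)|\le C_\nu\,(1-|w|)^{-2\nu}\max_{n\le\nu}|h_n|$. The functions of bounded valence with $\sup_{|w|\le1-c}|h|=1$ thus form a normal family. If (ii) failed, a nonzero limit of such functions would vanish on a segment.
\end{proof}

Given a finite set $E\subset\CC$, we define
\begin{equation}
\label{eq:W}
W:=\{1\}\cup\big\{e/|e|\,,\ e\in E\setminus\{0\}\big\}\subset\Sone\,,\qquad\varrho=\varrho(z):={\rm dist}\,(z,W)\,.
\end{equation}
A point $z$ with $1<|z|\le2$ is called \emph{tangential} if $|z|-1\le\varrho/4$. For such a point, the disk $\Delta_z$ of center $z$ and radius $\varrho/4$ avoids $E$: the distance from $z$ to the half-line $\RR^+\omega$, $\omega\in W$, is at least $\frac12\,|z/|z|-\omega|\ge3\varrho/8$. We introduce the segment
\[
I_z:=\big\{z+t\,z/|z|\,,\ \varrho/16\le t\le\varrho/8\big\}\,.
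\]
If $h$ is holomorphic and tame on $\UU$ and extends to $\Delta_z$, Lemma~\ref{lm:algebraic} gives
\begin{equation}
\label{eq:doubling}
\sup_{|w-z|\le\varrho/8}|h(w)|\le C\,\sup_{I_z}|h|\,.
\end{equation}

\subsection{The resolvent along a ray}

\begin{proposition}
\label{prop:ray}
Let $T\in\calT_\delta$ with $K=K(T)<+\infty$, let $\varphi\in\calR_D$ with $\|\varphi\|=1$, and let $\omega\in\Sone$. Then $v(s):=s\,\omega\,R((1+s)\,\omega)\,\varphi$ satisfies
\[
\int_0^{+\infty}\|v'(s)\|\dd s\le C\,K\log2K\,,\qquad\Big\|\sup_{s>0}|v(s)|\Big\|_{L^2(\Sone)}\le C\,K\sqrt{\log2K}\,.
\]
\end{proposition}

\begin{proof}
We set $X(s):=s\,\omega\,R((1+s)\omega)$ and $Y(s):=s\,X'(s)=X(s)-X(s)^2$. Then $\|X(s)\|\le K$, and the Cauchy estimate for $R'=-R^2$ gives $\|Y(s)\|\le5K$. The function $\psi(s):=\|Y(s)\varphi\|=s\,\|v'(s)\|$ is tame. In view of Lemma~\ref{lm:monomial}~(i), the first estimate follows once we show that
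\begin{equation}
\label{eq:flat}
0<\varepsilon\le\psi\le C_0\,\varepsilon\quad\text{on }[a,b]
\end{equation}
implies $\log(b/a)\le C\log2K$. Here $C_0$ is the constant given by that lemma.

\medskip
\noindent\emph{A first bound for $b/a$.} Let $s,t\in[a,b]$. Lemma~\ref{lm:monomial}~(ii), applied to a multiple of ${\rm Re}\,\langle v(\cdot),v(s)-v(t)\rangle$, gives
\begin{equation}
\label{eq:diam}
\|v(s)-v(t)\|\le C_1\,\varepsilon\,,
\end{equation}
with $C_1=C_1(N,\delta)$. The resolvent identity reads $(t-s)\,X(t)X(s)=t\,X(s)-s\,X(t)$. Dividing by $t-s$ and differentiating in $t$, we get
\[
Y(t)\,v(s)=\frac s{s-t}\,Y(t)\,\varphi-\frac{s\,t}{(s-t)^2}\,\big(v(s)-v(t)\big)\,.
\]
Hence there is $\Lambda=\Lambda(N,\delta)>1$ such that
\begin{equation}
\label{eq:step}
\|Y(t)\,v(s)\|\le\frac\varepsilon4\quad\text{if }s\le t/\Lambda\,,\qquad\|Y(t)\,v(s)-Y(t)\,\varphi\|\le\frac\varepsilon4\quad\text{if }s\ge\Lambda\,t\,.
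\end{equation}

We now use a dyadic tree argument in the manner of {\sc James} \cite{james}. Assume that the points $s_i:=a\,\Lambda^{2i}$, $0\le i<2^n$, lie in $[a,b]$. Consider a dyadic block of indices, and let $x,y$ be the means of $v(s_i)-v(a)$ over its two halves. Let $i_0$ be the last index of the first half and $t:=\Lambda\,s_{i_0}$. Then \eqref{eq:step} gives $\|Y(t)(y-x)\|\ge\varepsilon/2$, so $\|y-x\|\ge\varepsilon/(10K)$ and
\[
\frac{\|x\|^2+\|y\|^2}2\ge\Big\|\frac{x+y}2\Big\|^2+\frac{\varepsilon^2}{400\,K^2}\,.
\]
We average over the blocks of each generation and sum over the $n$ generations. With \eqref{eq:diam}, we obtain $n\le400\,C_1^2K^2$. Thus $b/a$ is bounded by a nondecreasing function of $K$ that depends only on $N$ and $\delta$.

\medskip
\noindent\emph{The bound is polynomial.} For $\kappa\ge1$, let $L(\kappa)$ be the supremum of $1$ and of the ratios $b/a$, taken over all $T\in\calT_\delta$ with $K(T)\le\kappa$ and all $\varphi,\omega,\varepsilon,a,b$ that satisfy \eqref{eq:flat}. We have just seen that $L$ is finite. It is nondecreasing, and it is semialgebraic by Lemma~\ref{lm:tame}. By (F4), $L(\kappa)\le C\,\kappa^C$. The first estimate is proved.

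\medskip
\noindent\emph{The maximal function.} We can now split $(0,+\infty)$ into at most $C\log2K$ intervals $I$ with $\int_I\|v'\|\le K$. For any $s_I\in I$, we have $\sup_I|v|\le|v(s_I)|+\int_I|v'|$ pointwise on $\Sone$, and the right hand side has $L^2$ norm at most $2K$. It remains to sum the squares over the intervals $I$.
\end{proof}

\subsection{The maximal inequality}

For $\varphi\in\calR_D$ and $\zeta\in\Sone$, we set
\[
M\varphi(\zeta):=\sup_{z\in\UU}\,(|z|-1)\,\big|(R(z)\varphi)(\zeta)\big|\,.
\]

\begin{proposition}
\label{prop:max}
Let $T\in\calT_\delta$ with $K=K(T)<+\infty$. For all $\varphi\in\calR_D$, there holds
\[
\|M\varphi\|_{L^2(\Sone)}\le C\,K^2\sqrt{\log2K}\;\|\varphi\|\,.
\]
\end{proposition}

\begin{proof}
Let $A,B$ be as in \eqref{eq:class} and let $(b_i)$ be an orthonormal basis of $\calK_B$. The $N\delta$ functions $\langle R(z)\varphi,b_i\rangle$ are holomorphic and tame on $\UU$. We let $E$ be the union of their exceptional sets in Lemma~\ref{lm:algebraic}, and we define $W$ by \eqref{eq:W}. The set $W$ has at most $C$ points and does not depend on $\zeta$.

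We now fix $\zeta\in\Sone$, and write $\mathbf A:=A(\zeta)$, $u(z):=(R(z)\varphi)(\zeta)$, and
\[
\mathfrak m:=\max_{\omega\in W}\,\sup_{s>0}\,s\,|u((1+s)\,\omega)|\,.
\]
By Proposition~\ref{prop:ray} and the maximum principle for $z\,u(z)$, it suffices to prove
\begin{equation}
\label{eq:pointwise}
(|z|-1)\,|u(z)|\le C\,K\,\mathfrak m\,,\quad1<|z|\le2\,.
\end{equation}
Lemma~\ref{lm:class} gives $\|(z-\mathbf A)^{-1}\|\le K/(|z|-1)$. Since $f\mapsto Tf-Af$ vanishes on $B\,H$, we have
\begin{equation}
\label{eq:x}
(z-\mathbf A)\,u(z)=x(z):=\varphi(\zeta)+\sum_i\langle R(z)\varphi,b_i\rangle\,(Tb_i-Ab_i)(\zeta)\,.
\end{equation}

\medskip
\noindent\emph{Nontangential points.} We claim that
\begin{equation}
\label{eq:cone}
(|w|-1)\,|u(w)|\le C\,\mathfrak m\quad\text{if }1<|w|\le3\text{ and }\varrho(w)\le32\,(|w|-1)\,.
\end{equation}
Let $\omega\in W$ be closest to $w$, and set $s:=|w|-1$, $a:=1/|w|$. The components of $G(t):=u(\omega/m_a(t))$ are holomorphic on $\DD$ and have bounded valence. For $t\in[-1/2,0]$, we have $m_a(t)\in[a,1)$ and $1-m_a(t)\ge(1-a)/3\ge s/9$, so $|G(t)|\le9\,\mathfrak m/s$. Moreover $u(w)=G(t_0)$ with $t_0:=m_a(\omega/w)$, and
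\[
1-|t_0|^2=\frac{(1-a^2)^2}{|1-a\,\omega/w|^2}\ge c\,.
\]
Lemma~\ref{lm:algebraic}~(ii) gives \eqref{eq:cone}. This proves \eqref{eq:pointwise} when $z$ is not tangential.

\medskip
\noindent\emph{Tangential points.} Let $z$ be tangential. Then $x$ extends holomorphically to $\Delta_z$, and \eqref{eq:x} extends $u$ meromorphically. Let $a_1,\dots,a_N$ be the eigenvalues of $\mathbf A$, and set
\[
\beta(w):=\prod_{l=1}^N\frac{w-a_l}{\varrho+|z-a_l|}\,,\qquad\varrho=\varrho(z)\,.
\]
On $\Delta_z$, we have $|\beta|\le1$, and $\beta\,u$ is holomorphic. By \eqref{eq:cone}, $|u|\le C\,\mathfrak m/\varrho$ on $I_z$. Hence \eqref{eq:doubling} gives $|\beta\,u|\le C\,\mathfrak m/\varrho$ for $|w-z|\le\varrho/8$. We choose a radius in $[\varrho/16,\varrho/8]$ that differs from each $|z-a_l|$ by at least $\varrho/(64N)$. On the circle of center $z$ with this radius, $|\beta|\ge c$, so $|u|\le C\,\mathfrak m/\varrho$. Cauchy's formula for $x$ on this circle, with $x(w)=(z-\mathbf A)\,u(w)+(w-z)\,u(w)$, yields
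\[
u(z)=\frac1{2i\pi}\oint\frac{u(w)}{w-z}\dd w+(z-\mathbf A)^{-1}\,\frac1{2i\pi}\oint u(w)\dd w\,.
\]
The first term is at most $C\,\mathfrak m/\varrho$ and the second is at most $C\,K\,\mathfrak m/(|z|-1)$. This proves \eqref{eq:pointwise}.
\end{proof}

\section{Proof of the main result}
\label{sect3}

Throughout subsections~\ref{sub:contour} to \ref{sub:calculus}, we fix $\rho\in(1,2]$. For a scalar or matrix polynomial $\pol$, we write $\|\pol\|_\rho:=\sup_{|z|\le\rho}\|\pol(z)\|$. No constant depends on $\rho$.

\subsection{An estimate for contour integrals}
\label{sub:contour}

\begin{lemma}
\label{lm:contour}
Let $\Phi,a_1,\dots,a_n$ be holomorphic and tame on $\UU$, with $n\le C$ and $|a_i|\le C$. Let $\Psi$ be a function on the range of $a=(a_1,\dots,a_n)$, whose modulus and Lipschitz constant are at most $C$. Then for every scalar polynomial $\pol$,
\[
\Big|\oint_{|z|=\rho}\pol(z)\,\Psi(a(z))\,\Phi(z)\dd z\Big|\le C\,\|\pol\|_\rho\,\sup_{z\in\UU}\,(|z|-1)\,|\Phi(z)|\,.
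\]
\end{lemma}

\begin{proof}
We may assume that the supremum equals $1$.

\medskip
\noindent\emph{Splitting $\Phi$.} Let $W$ be associated by \eqref{eq:W} with the exceptional set of $\Phi$. Then
\begin{equation}
\label{eq:poles}
|\Phi(z)|\le C\sum_{\omega\in W}\frac1{|z-\omega|}\,,\quad z\in\UU\,.
\end{equation}
This follows from \eqref{eq:doubling} at tangential points, and from $\varrho(z)\le4\,(|z|-1)$ elsewhere. We show by induction on $\#W$ that \eqref{eq:poles} implies $\Phi=\sum_{\omega\in W}b_\omega/(z-\omega)$, where each $b_\omega$ is holomorphic, tame and bounded by $C$.

This is clear if $\#W=1$. Otherwise we fix $\omega_0\in W$, and for the other $\omega\in W$ we set
\[
\varepsilon_\omega:=\frac{|\omega-\omega_0|}2\,,\qquad\beta_\omega(z):=\frac{z-\omega}{z-(1-\varepsilon_\omega)\,\omega}\,.
\]
For $|z|\ge1$, the denominator has modulus at least $\varepsilon_\omega$, hence at least $(\varepsilon_\omega+|z-\omega|)/3$. Therefore
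\[
|\beta_\omega(z)|\le\min\Big(3,\,6\,\frac{|z-\omega|}{|z-\omega_0|}\Big)\,,\qquad|\beta_\omega(z)-\beta_\omega(\omega_0)|\le3\,\frac{|z-\omega_0|}{|z-\omega|}\,.
\]
We also have $|\beta_\omega(\omega_0)|\ge2/3$. With $\beta:=\prod_{\omega\neq\omega_0}\beta_\omega/\beta_\omega(\omega_0)$, the function $b_{\omega_0}:=(z-\omega_0)\,\beta\,\Phi$ is bounded by $C$, and $(1-\beta)\,\Phi$ satisfies \eqref{eq:poles} with $W\setminus\{\omega_0\}$. This completes the induction.

We can include $b_\omega$ among the $a_i$, so we are reduced to $\Phi=1/(z-\omega)$. The integral then equals $2i\pi\,\Pi_+(\pol_\rho\,\theta)(\omega/\rho)$, where $\pol_\rho(\zeta):=\pol(\rho\zeta)$ and $\theta(\zeta):=\Psi(a(\rho\zeta))$. It remains to prove $\|\Pi_-(\pol_\rho\,\theta)\|_\infty\le C\,\|\pol\|_\rho$.

\medskip
\noindent\emph{A Besov estimate.} For a function $f$ on $\Sone$, we set
\[
[f]:=\sum_{\nu\ge0}2^{\nu/2}\,\big\|f(\ee^{i\,2^{-\nu}}\cdot)-f\big\|_{L^2}\,.
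\]
The function $h(\zeta):=a_i(\rho/\zeta)$ is holomorphic near $\overline\DD$, and $\|h'\|_{L^1(\Sone)}\le C$ by (F1). We use the Hardy--Littlewood inequality \cite[Theorem 5.11]{duren}:
\[
\int_0^1(1-t)^{-1/2}\,\|h'(t\,\cdot)\|_{L^2}\dd t\le C\,\|h'\|_{L^1}\,.
\]
Let $h_j$ be the part of $h$ with frequencies in $[2^j,2^{j+1})$. Since $2^j\|h_j\|_{L^2}\le C\,\|h'(t\,\cdot)\|_{L^2}$ for $1-t\in[2^{-j-2},2^{-j-1}]$, we get $\sum_j2^{j/2}\|h_j\|_{L^2}\le C$. Consequently
\[
[h]\le C\sum_{j,\nu\ge0}2^{\nu/2}\min(1,2^{j-\nu})\,\|h_j\|_{L^2}\le C\,,
\]
and $[\theta]\le C$ because $\Psi$ is Lipschitz.

Let $\theta_\nu$ be the part of $\theta$ with frequencies in $(-2^{\nu+1},-2^\nu]$. By Parseval's identity, $\sum_\nu2^{\nu/2}\|\theta_\nu\|_{L^2}\le C\,[\theta]$. Since $\Pi_-(\pol_\rho\,\theta_\nu)$ has fewer than $2^{\nu+1}$ frequencies, we conclude that
\[
\|\Pi_-(\pol_\rho\,\theta)\|_\infty\le\sum_\nu2^{(\nu+1)/2}\,\|\pol_\rho\,\theta_\nu\|_{L^2}\le C\,\|\pol\|_\rho\,.\qedhere
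\]
\end{proof}

\subsection{Decomposition into rational data}

For $\lambda\in\DD$, we define
\[
k_\lambda(\zeta):=\frac{\sqrt{1-|\lambda|^2}}{1-\bar\lambda\,\zeta}\,,\qquad V_\lambda f:=k_\lambda\,(f\circ m_\lambda)\,,\qquad e_{\lambda,l}:=k_\lambda\,m_\lambda^l\quad(0\le l<D)\,.
\]
The operator $V_\lambda$ is a unitary involution of $L^2$ that commutes with $\Pi_+$, and $e_{\lambda,l}\,\mathbf e_\alpha$ is a unit vector of $\calR_D$. We let ${\rm d}\mathcal A$ be the area measure and ${\rm d}\tau:=(1-|\lambda|^2)^{-2}\dd\mathcal A$ the hyperbolic one. The pseudo-hyperbolic distance on $\DD$ is $|m_\lambda(\mu)|$, and $\Delta(\lambda,t)$ denotes its open disks. We fix a smooth function $\chi$ with compact support in $(0,4^{-D})$ and integral $1$.

\begin{lemma}
\label{lm:repr}
Let $B$ be a Blaschke product with zeros $\lambda_1,\dots,\lambda_D$. For $\lambda\in\DD$, write $\prod_i(t-m_\lambda(\lambda_i))=\sum_{j=0}^D\varsigma_j\,t^j$, and set
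\begin{equation}
\label{eq:cl}
c_l(\lambda):=\frac1\pi\,\chi(|\varsigma_0|^2)\,(\bar\varsigma_1-\bar\varsigma_0\,\varsigma_{D-1})\,\varsigma_{l+1}\,.
\end{equation}
Then $c_l$ vanishes outside $\bigcup_i\Delta(\lambda_i,1/2)$, and for all $f\in H$,
\[
f-\sum_{l=0}^{D-1}\int_\DD c_l(\lambda)\,e_{\lambda,l}\;(V_\lambda f)(0)\dd\tau(\lambda)\in B\,H\,.
\]
\end{lemma}

\begin{proof}
The support property follows from $|\varsigma_0|=\prod_i|m_\lambda(\lambda_i)|$. We may assume $N=1$. Let $b\in\calK_B$, and let $b^\#$ be the rational function that equals $\bar b/\zeta$ on $\Sone$. Then $B\,b^\#$ is holomorphic near $\overline\DD$. Let $\chi_1$ be the primitive of $\chi$ that vanishes at $0$, so that $\chi_1(|B|^2)$ equals $1$ near $\Sone$ and $0$ near the $\lambda_i$. Green's formula gives
\[
\langle f,b\rangle=\frac1{2i\pi}\oint_{\Sone}f\,b^\#\,\chi_1(|B|^2)\dd\zeta=\int_\DD\mathcal I(f,b,B)\dd\mathcal A\,,\quad\mathcal I(f,b,B):=\frac1\pi\,f\,b^\#B\,\overline{B'}\,\chi(|B|^2)\,.
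\]
On $\Sone$, we have $\zeta\,m_\lambda'/m_\lambda=|k_\lambda|^2$. Hence $(V_\lambda f)\,(V_\lambda b)^\#=m_\lambda'\cdot(f\,b^\#)\circ m_\lambda$, and
\[
(1-|\lambda|^2)^2\;\mathcal I(f,b,B)(\lambda)=\mathcal I(V_\lambda f,V_\lambda b,B_\lambda)(0)\,,\qquad B_\lambda(t):=\frac{\sum_j\varsigma_j\,t^j}{\sum_j\bar\varsigma_j\,t^{D-j}}\,,
\]
because $B_\lambda$ is a unimodular multiple of $B\circ m_\lambda$. We have $B_\lambda(0)=\varsigma_0$ and $B_\lambda'(0)=\varsigma_1-\varsigma_0\,\bar\varsigma_{D-1}$. Since $V_\lambda b\in\calK_{B_\lambda}$, the function $V_\lambda b\cdot\sum_j\bar\varsigma_j\,t^{D-j}$ is a polynomial of degree less than $D$. The value at $0$ of $B_\lambda\,(V_\lambda b)^\#$ is the conjugate of its coefficient of degree $D-1$, namely $\sum_l\varsigma_{l+1}\,\langle e_{\lambda,l},b\rangle$. Therefore
\[
\langle f,b\rangle=\sum_l\int_\DD c_l(\lambda)\,(V_\lambda f)(0)\,\langle e_{\lambda,l},b\rangle\dd\tau(\lambda)
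\]
for all $b\in\calK_B$, as claimed.
\end{proof}

We let $\calP g$ denote the Poisson extension to $\DD$ of a function $g$ on $\Sone$.

\begin{lemma}
\label{lm:carleson}
Let $Z\subset\DD$ be a compact tame set of dimension at most $1$, and let $\Omega$ be the set of points at pseudo-hyperbolic distance at most $1/2$ from $Z$. Then
\[
\int_\Omega(1-|\lambda|^2)\,|\calP g(\lambda)|^2\dd\tau(\lambda)\le C\,\|g\|_{L^2(\Sone)}^2\,.
\]
\end{lemma}

\begin{proof}
By Carleson's theorem \cite[Theorem I.5.6]{garnett}, it suffices to show that the measure $(1-|\lambda|^2)\,\mathbf 1_\Omega\dd\tau$ gives mass at most $C\,t$ to every disk of radius $t$ centered at a point $\xi\in\Sone$. We choose a maximal family $(\mu_i)$ in $Z$ with mutual pseudo-hyperbolic distances at least $1/2$. The disks $\Delta(\mu_i,4/5)$ cover $\Omega$, and each has mass at most $C\,(1-|\mu_i|)$. Those that meet $\{|\lambda-\xi|<t\}$ lie in $\{|\lambda-\xi|<C\,t\}$, and we keep only these.

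The disks $\Delta(\mu_i,1/4)$ are disjoint. By (F1), at most $C$ of them contain a whole component of $Z$. Each of the others contains a part of $Z$ of length at least $c\,(1-|\mu_i|)$. Thus (F3) gives $\sum_i(1-|\mu_i|)\le C\,t$.
\end{proof}

\subsection{The case of the half-line}
\label{sub:calculus}

\begin{proposition}
\label{prop:calculus}
Let $T\in\calT_\delta$ with $K=K(T)<+\infty$, and set $\Theta:=K^2\sqrt{\log2K}$. For every $n\ge1$ and every $n\times n$ matrix $\pol=(\pol_{ij})$ of polynomials, the operator $\pol(T)=(\pol_{ij}(T))$ on $H^{\oplus n}$ satisfies
\[
\|\pol(T)\|\le C\,\Theta\,\sup_{|z|\le1}\|\pol(z)\|\,.
\]
\end{proposition}

\begin{proof}
It suffices to prove $\|\pol(T)\|\le C\,\Theta\,\|\pol\|_\rho$ and to let $\rho$ tend to $1$. In the formula $2i\pi\,\pol(T)=\oint_{|z|=\rho}\pol(z)\otimes R(z)\dd z$, we decompose
\[
R(z)=T_{(z-A)^{-1}}+\mathcal F(z)\,.
\]
Lemma~\ref{lm:contour} with $\Psi=1$, applied to the entries of $(z-A(\zeta))^{-1}$, gives $\|\pol(A(\zeta))\|\le C\,K\,\|\pol\|_\rho$ for all $\zeta\in\Sone$. This bounds the contribution of the Toeplitz part. For $f,h\in H^{\oplus n}$, it remains to estimate
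\[
\mathcal J:=\sum_{i,j}\oint_{|z|=\rho}\pol_{ij}(z)\,\langle\mathcal F(z)f_j,h_i\rangle\dd z\,.
\]

\medskip
\noindent\emph{Reduction to a positive kernel.} For $z\in\UU$, we list with multiplicity the zeros in $\DD$ of $\det(B\,(z-A))$ and those of $\det(B\,(\bar z-A^*))$. We complete the list by copies of $0$ so that it has $D$ terms, and we call it $Z(z)$. Let $B_z$ be the Blaschke product with these zeros. By Lemma~\ref{lm:class}, $\mathcal F(z)$ and $\mathcal F(z)^*$ vanish on $B_zH$. We let $c_l(z,\lambda)$ be the functions \eqref{eq:cl} associated with $B_z$. Lemma~\ref{lm:repr}, applied to both $f_j$ and $h_i$, gives
\[
\mathcal J=\sum_{l,l',\alpha,\alpha'}\iint\bigg(\oint_{|z|=\rho}\widetilde\pol(z)\,c_l(z,\lambda)\,\overline{c_{l'}(z,\mu)}\,\big\langle\mathcal F(z)\,e_{\lambda,l}\mathbf e_\alpha,e_{\mu,l'}\mathbf e_{\alpha'}\big\rangle\dd z\bigg)\dd\tau(\lambda)\dd\tau(\mu)\,,
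\]
where $\widetilde\pol(z):=\sum_{i,j}\pol_{ij}(z)\,(V_\lambda f_j)_\alpha(0)\,\overline{(V_\mu h_i)_{\alpha'}(0)}$. This scalar polynomial satisfies
\[
\|\widetilde\pol\|_\rho\le\|\pol\|_\rho\,\widetilde f(\lambda)\,\widetilde h(\mu)\,,\qquad\widetilde f(\lambda):=\sqrt{1-|\lambda|^2}\;|f(\lambda)|\,.
\]

The two determinants do not vanish on $\Sone$. By the residue theorem, the number of zeros $\lambda_i$ of the first one is therefore independent of $z$, and the elementary symmetric functions of the $m_\lambda(\lambda_i)$ are holomorphic in $z\in\UU$. For the second determinant, they are antiholomorphic. All these functions are tame and bounded by $2^D$. By \eqref{eq:cl}, the product $c_l(z,\lambda)\,\overline{c_{l'}(z,\mu)}$ thus has the form $\Psi(a(z))$ required in Lemma~\ref{lm:contour}, uniformly in $\lambda$ and $\mu$. We obtain
\begin{equation}
\label{eq:J}
|\mathcal J|\le C\,\|\pol\|_\rho\iint_\Sigma\calN(\lambda,\mu)\,\widetilde f(\lambda)\,\widetilde h(\mu)\dd\tau(\lambda)\dd\tau(\mu)\,,
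\end{equation}
with
\begin{align*}
\calN(\lambda,\mu)&:=\max_{l,l',\alpha,\alpha'}\,\sup_{z\in\UU}\,(|z|-1)\,\big|\langle\mathcal F(z)\,e_{\lambda,l}\mathbf e_\alpha,e_{\mu,l'}\mathbf e_{\alpha'}\rangle\big|\,,\\
J(\lambda)&:=\big\{t\in[0,2\pi]\,,\ |m_\lambda(\lambda')|\le1/2\text{ for some }\lambda'\in Z(\rho\,\ee^{it})\big\}\,,\\
\Sigma&:=\big\{(\lambda,\mu)\in\DD^2\,,\ J(\lambda)\cap J(\mu)\neq\emptyset\big\}\,.
\end{align*}
The set $Z:=\bigcup_{|z|=\rho}Z(z)$ is compact in $\DD$, tame, and of dimension at most $1$. With $\Omega$ as in Lemma~\ref{lm:carleson}, we have $\Sigma\subset\Omega\times\Omega$. Since $|f|\le\calP|f|$ on $\DD$, we also have
\begin{equation}
\label{eq:embedding}
\int_\Omega\widetilde f^{\,2}\dd\tau\le C\,\|f\|^2\,,\qquad\int_\Omega\widetilde h^{\,2}\dd\tau\le C\,\|h\|^2\,.
\end{equation}

\medskip
\noindent\emph{Rows and columns of the kernel.} We claim that
\begin{equation}
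\label{eq:rows}
\sup_\lambda\int_\Omega\calN(\lambda,\mu)^2\dd\tau(\mu)+\sup_\mu\int_\Omega\calN(\lambda,\mu)^2\dd\tau(\lambda)\le C\,\Theta^2\,.
\end{equation}
If $g$ is a rational function of bounded degree with $|g|\le1$ on $\Sone$, Cauchy's formula gives $|(\Pi_+g)'(\mu)|\le1/(1-|\mu|)$. Lemma~\ref{lm:monomial}~(ii) on each radius then shows that $|\Pi_+g|\le C$. For $\varphi:=e_{\lambda,l}\mathbf e_\alpha$, we apply this to
\[
T_{(z-A)^{-1}}\,\varphi=V_\lambda\,\Pi_+\big(\zeta^l\,(z-A\circ m_\lambda)^{-1}\mathbf e_\alpha\big)\,,
\]
and we find
\[
(|z|-1)\,|\mathcal F(z)\,\varphi|\le G:=M\varphi+C\,K\,|k_\lambda|\quad\text{on }\Sone\,,\text{ for all }z\in\UU\,.
\]
By Proposition~\ref{prop:max}, $\|G\|_{L^2}\le C\,\Theta$. For $u\in H$, the number $\langle u,e_{\mu,l'}\mathbf e_{\alpha'}\rangle$ is a Taylor coefficient of $V_\mu u$. The Cauchy and Harnack inequalities on the circle of radius $1/2$ bound it by $C\sqrt{1-|\mu|^2}\;\calP|u|(\mu)$. Hence
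\[
\sup_{z\in\UU}\,(|z|-1)\,|\langle\mathcal F(z)\varphi,e_{\mu,l'}\mathbf e_{\alpha'}\rangle|\le C\sqrt{1-|\mu|^2}\;\calP G(\mu)\,,
\]
and Lemma~\ref{lm:carleson} bounds the first term in \eqref{eq:rows}. The second term is treated in the same way with $T^*$, which belongs to $\calT_\delta$ and has the same Kreiss constant.

\medskip
\noindent\emph{Splitting the support.} Each $J(\lambda)$ is a union of at most $C$ compact intervals. When two compact intervals meet, one of them contains an endpoint of the other. Thus $\Sigma=\Sigma_1\cup\Sigma_2$, where $\Sigma_1$ is the set of $(\lambda,\mu)$ such that $J(\lambda)$ contains an endpoint of a component of $J(\mu)$, and $\Sigma_2$ is defined symmetrically. For fixed $\mu$, the section $\{\lambda\,,\ (\lambda,\mu)\in\Sigma_1\}$ is covered by at most $C$ closed pseudo-hyperbolic disks of radius $1/2$, so its $\tau$-measure is at most $C$. By the Cauchy--Schwarz inequality, \eqref{eq:embedding} and \eqref{eq:rows},
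\[
\iint_{\Sigma_1}\calN\,\widetilde f\,\widetilde h\le\Big(\iint_{\Omega\times\Omega}\calN^2\,\widetilde f(\lambda)^2\Big)^{1/2}\Big(\iint_{\Sigma_1}\widetilde h(\mu)^2\Big)^{1/2}\le C\,\Theta\,\|f\|\,\|h\|\,.
\]
The integral over $\Sigma_2$ is bounded by exchanging the roles of $\lambda$ and $\mu$. Together with \eqref{eq:J}, this completes the proof.
\end{proof}

\subsection{The semigroup estimate}

We now prove Theorem~\ref{thm:main}, except for its last assertion, which is proved in subsection~\ref{sub:sharp}. The implication (iv)$\Rightarrow$(i) and the first inequality in \eqref{eq:main} are immediate. The Neumann series gives (i)$\Rightarrow$(iii), and \eqref{eq:companion} gives (ii)$\Leftrightarrow$(iii).

Assume (iii). We have $T=\mathbf L^{-1}\mathbf M$, where $\mathbf L:={\rm diag}(I,\dots,I,Q_k)$ and $\mathbf M$ are difference operators with $kN$ components. The Fourier transform in $(j_2,\dots,j_d)$ turns them into multiplication by one-dimensional difference operators $\mathbf L(\eta),\mathbf M(\eta)$, which depend continuously in norm on $\eta\in(\RR/2\pi\ZZ)^{d-1}$. Such a multiplication operator is invertible if and only if all its fibers are, and its norm is the supremum of the norms of its fibers. Hence $T(\eta):=\mathbf L(\eta)^{-1}\mathbf M(\eta)$ is well defined and $K(T(\eta))\le K$. By Lemma~\ref{lm:class}, $T(\eta)\in\calT_\delta$ with $\delta=(4kN+1)(p+r)$. Proposition~\ref{prop:calculus} gives, for every matrix polynomial $\pol$,
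\[
\|\pol(T)\|=\sup_\eta\|\pol(T(\eta))\|\le C\,K^2\sqrt{\log2K}\;\sup_{|z|\le1}\|\pol(z)\|\,.
\]
We conclude with Paulsen's theorem \cite[Chapter 9]{paulsen}: if a Hilbert space operator $T$ satisfies $\|\pol(T)\|\le C'\sup_{|z|\le1}\|\pol(z)\|$ for all matrix polynomials, then there is an invertible $S$ with $\|STS^{-1}\|\le1$ and $\|S\|\,\|S^{-1}\|\le C'$. \qed

\subsection{The case of strongly stable schemes}

We prove Theorem~\ref{thm:gks}. Constants may now depend on the scheme.

For zero initial data, the solution is a convolution $u^n=\sum_\nu\mathcal H^{(n-\nu)}(F^\nu+g^\nu)$, with $\sum_{n\ge0}z^{-n}\mathcal H^{(n)}=z^kP(z)^{-1}$ for large $z$. Strong stability gives $\|\mathcal H^{(n)}\|\le C_\gamma\,\ee^{\gamma n}$ for all $\gamma>0$. The series thus converges on $\UU$, where $P(z)$ is invertible. By Plancherel's theorem, strong stability bounds its sum on each circle $|z|=\ee^\gamma$. Let $\mathcal B_0$ be the restriction of $\mathcal B$ to boundary sources, and let $\mathcal C\,U:=\Gamma U_0$. Using \eqref{eq:companion}, we get for $1<|z|\le2$
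\begin{equation}
\label{eq:four}
\|R(z)\|\le\frac C{|z|-1}\,,\quad\|R(z)\,\mathcal B_0\|+\|\mathcal C\,R(z)\|\le\frac C{\sqrt{|z|-1}}\,,\quad\|\mathcal C\,R(z)\,\mathcal B_0\|\le C\,.
\end{equation}

We borrow an idea from scattering theory \cite{LP}. We store the future boundary data in an incoming channel $G=(G_\nu)_{\nu\in\NN}$ and the past traces in an outgoing channel $Y=(Y_\nu)_{\nu\in\NN}$, and we set
\[
\mathbf T(G,U,Y):=\big((G_1,G_2,\dots)\,,\ T\,U+\mathcal B_0\,G_0\,,\ (\mathcal C\,U,Y_0,Y_1,\dots)\big)\,.
\]
Reading $\nu$ as the normal index $j_1$, we view $G$ and $Y$ as elements of $\ell^2(\mathcal G)$ with $rN$ and $qN$ components. Then $\mathbf T$ is the evolution operator of a scheme \eqref{eq:scheme} with two time levels that satisfies Assumption~\ref{as:solv}. Its resolvent is block triangular. The diagonal blocks are $R(z)$ and the resolvents of two shifts. The other blocks are $R\,\mathcal B_0\,E_1$, $E_2\,\mathcal C\,R$ and $E_2\,\mathcal C\,R\,\mathcal B_0\,E_1$, where
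\[
E_1(z)\,G:=\sum_{\nu\ge0}z^{-\nu-1}G_\nu\,,\qquad E_2(z)\,y:=(z^{-\nu-1}y)_{\nu\ge0}
\]
have norm at most $(|z|^2-1)^{-1/2}$. By \eqref{eq:four}, $K(\mathbf T)$ is finite. Theorem~\ref{thm:main} shows that $\mathbf T$ and $T$ are power bounded.

Assume first $F=0$. We apply $\mathbf T^n$ and $\mathbf T^{n+1}$ to $((g^k,\dots,g^n,0,\dots),U^0,0)$ and obtain
\begin{equation}
\label{eq:causal}
\|u^n\|^2+\sum_{\nu\le n}\|\Gamma u^\nu\|^2\le C\,\Big(\|U^0\|^2+\sum_{k\le\nu\le n}\|g^\nu\|^2\Big)\,.
\end{equation}
Multiplying \eqref{eq:causal} by $\ee^{-2\gamma n}$ bounds the supremum in Theorem~\ref{thm:gks}. Multiplying it by $(1-\ee^{-2\gamma})\,\ee^{-2\gamma n}$ and summing over $n$ bounds $\mathcal E_\gamma$.

By linearity, it remains to treat the case $U^0=0$, $g=0$. Then $\mathcal E_\gamma\le C\,\mathcal S_\gamma$ by assumption. Duhamel's formula gives $\|u^n\|\le C\sum_{\nu\le n}\|F^\nu\|$, hence $\ee^{-2\gamma n}\|u^n\|^2\le C\,\mathcal S_\gamma$ by the Cauchy--Schwarz inequality. \qed

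\section{Example and counterexample}
\label{sect4}

\subsection{Scalar schemes with Dirichlet conditions}

We prove Theorem~\ref{thm:dirichlet}. Under additional assumptions, scalar Dirichlet problems are known to be strongly stable \cite{GT}. To avoid these assumptions, we check condition (ii) of Theorem~\ref{thm:main} directly, with the multiplier of \cite{Cou2}. The constants below depend on the scheme but not on the tangential frequency $\eta$.

For fixed $\eta$, the operator $P(z)$ is the Toeplitz operator whose symbol is a Laurent polynomial $\widehat P(z,\zeta)=\sum_\sigma z^\sigma\widehat Q_\sigma(\zeta)$ with frequencies in $[-p,p]$. Since $Q_k$ is invertible, $\widehat Q_k$ is bounded below on $\Sone$ and has winding number zero. Stability on $\ZZ^d$ means that the companion matrices of the polynomials $\widehat P(\cdot,\zeta)$, $\zeta\in\Sone$, are uniformly power bounded. As $\widehat Q_k/\widehat P$ is an entry of their resolvent, we get
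\begin{equation}
\label{eq:lower}
|\widehat P(z,\zeta)|\ge c\,(|z|-1)\,,\quad z\in\UU\,,\ \zeta\in\Sone\,.
\end{equation}
Letting $z\to\infty$, we see that $\widehat P(z,\cdot)$ has winding number zero for all $z\in\UU$. It thus factors as
\[
\widehat P=\vartheta\,P_+P_-\,,\qquad P_+=\prod_i(1-a_i\,\zeta)\,,\quad P_-=\prod_i(1-b_i/\zeta)\,,
\]
with $\vartheta\neq0$, $a_i,b_i\in\DD$, and at most $p$ factors in each product. The coefficients of $\widehat P$ are $O(|\vartheta|)$, and the Fourier coefficients of $1/P_\pm$ with index in $[-p,p]$ are $O(1)$. The Toeplitz operator is invertible: the solution to $P(z)\,u=f$ is
\begin{equation}
\label{eq:WH}
u=\vartheta^{-1}P_+^{-1}\,\Pi_+(f/P_-)\,.
\end{equation}

Let $\gamma:=|z|-1\in(0,1]$, and let $z_1,\dots,z_k\in\overline\DD$ be the roots of $\widehat P(\cdot,\zeta)$. We set $t:=\min_i|z-z_i|$ and $z':=z+t\,z/|z|$. Then $|z'-z_i|\le2\,|z-z_i|$, so \eqref{eq:lower} at $z'$ gives $|\widehat P(z,\zeta)|\ge c\,t$. The multiplier $\widehat M:=z\,\partial_z\widehat P-\frac k2\,\widehat P$ therefore satisfies
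\[
{\rm Re}\,\big(\widehat M\,\overline{\widehat P}\big)=\frac{|\widehat P|^2}2\sum_{i=1}^k\frac{|z|^2-|z_i|^2}{|z-z_i|^2}\ge c\,\gamma\,,
\]
and so
\begin{equation}
\label{eq:energy}
\forall\,w\in L^2(\Sone)\,,\quad\gamma\,\|w\|^2\le C\,|\langle\widehat M\,w,\widehat P\,w\rangle|\,.
\end{equation}

We first take $w=1/P_-$. Then $\widehat P\,w=\vartheta\,P_+$, and the right hand side of \eqref{eq:energy} only involves the coefficients of $w$ with index in $[-p,0]$. Hence $\gamma\,\|1/P_-\|^2\le C\,|\vartheta|$. Each Fourier coefficient of $f/P_-$ is at most $\|f\|\,\|1/P_-\|$, so \eqref{eq:WH} yields
\[
|\vartheta|\,\max_{0\le j<p}|u_j|^2\le\frac C\gamma\,\|f\|^2\,.
\]
We then take $w=u$. We have $\widehat P\,u=f+\Pi_-(\widehat P\,u)$, and both $\Pi_-(\widehat P\,u)$ and $\Pi_-(\widehat M\,u)$ only involve $u_0,\dots,u_{p-1}$. Therefore
\[
\gamma\,\|u\|^2\le C\,\|u\|\,\|f\|+C\,|\vartheta|\,\max_{0\le j<p}|u_j|^2\le C\,\|u\|\,\|f\|+\frac C\gamma\,\|f\|^2\,,
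\]
that is, $\gamma\,\|u\|\le C\,\|f\|$. For $|z|\ge2$, the bound in (ii) follows from continuity and from $z^{-k}P(z)\to Q_k$. Theorem~\ref{thm:main} gives the conclusion. \qed

\subsection{A three point scheme with extremal growth}
\label{sub:sharp}

We prove the last assertion of Theorem~\ref{thm:main}, which shows in particular that the linear bound of the matrix case fails on the half-line. In our example, a point source feeds a diffusion. The trace of the diffusion feeds a transported wave, which is then slowly amplified by a Jordan block. In this subsection, constants are absolute.

Let $\kappa\ge2$ be an integer. We let $(\boldsymbol\delta_j)$ be the canonical basis of $\ell^2(\NN)$, $\mathsf S$ the right shift, and $\mathsf A$ the self-adjoint contraction defined by $(\mathsf Ay)_j:=(y_{j-1}+y_{j+1})/2$ with the convention $y_{-1}:=y_0$. By reflection,
\[
\alpha_n:=\langle\mathsf A^n\boldsymbol\delta_0,\boldsymbol\delta_0\rangle=2^{-n}\binom n{\lfloor n/2\rfloor}
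\]
is comparable to $(n+1)^{-1/2}$. We set
\[
a:=1-\kappa^{-2}\,,\qquad\mathsf J:=(1-\kappa^{-4})\begin{pmatrix}1&0\\\kappa^{-3}&1\end{pmatrix}\,,
\]
so that $\mathsf J^n\mathbf e_1=(1-\kappa^{-4})^n\,(1,n\,\kappa^{-3})$ and $\|\mathsf J^n\|\le1+\kappa$. For $x,y\in\ell^2(\NN;\CC)$ and $w\in\ell^2(\NN;\CC^2)$, we define
\[
T(x,y,w):=\big(0\,,\ a\,\mathsf Ay+\kappa\,x_0\,\boldsymbol\delta_0\,,\ \mathsf S\,\mathsf J\,w+y_0\,\boldsymbol\delta_0\,\mathbf e_1\big)\,.
\]
This is an explicit scheme with $N=4$ and $d=k=p=r=1$.

\medskip
\noindent\emph{The Kreiss constant.} The operator $T$ is block triangular and has no spectrum in $\UU$. Let $\gamma:=|z|-1\in(0,1]$, $R_1:=(z-a\,\mathsf A)^{-1}$ and $R_2:=(z-\mathsf S\,\mathsf J)^{-1}$. We have
\[
\|R_1\|\le\frac1{\gamma+\kappa^{-2}}\,,\qquad\|R_2\|\le\frac{1+\kappa}\gamma\,,\qquad|\langle R_1\boldsymbol\delta_0,\boldsymbol\delta_0\rangle|\le\sum_{n\ge0}\frac{a^n\,\alpha_n}{|z|^{n+1}}\le\frac C{(\gamma+\kappa^{-2})^{1/2}}\,,
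\]
and
\[
\gamma^2\,\|R_2\,\boldsymbol\delta_0\mathbf e_1\|^2=\gamma^2\sum_{n\ge0}\frac{|\mathsf J^n\mathbf e_1|^2}{|z|^{2n+2}}\le C\,\Big(\gamma+\frac{\gamma^2\,\kappa^{-6}}{(\gamma+\kappa^{-4})^3}\Big)\le C\,(\gamma+\kappa^{-2})\,.
\]
The diagonal blocks of $R(z)$ are $1/z$, $R_1$ and $R_2$. The three other nonzero blocks have norms at most
\[
\kappa\,\|R_1\|\,,\qquad\|R_2\,\boldsymbol\delta_0\mathbf e_1\|\,\|R_1\|\,,\qquad\kappa\,\|R_2\,\boldsymbol\delta_0\mathbf e_1\|\,|\langle R_1\boldsymbol\delta_0,\boldsymbol\delta_0\rangle|\,.
\]
All six are bounded by $C\,\kappa/\gamma$. Hence $K=K(T)\le C\,\kappa$.

\medskip
\noindent\emph{The powers.} The last component of $T^{n+2}(\boldsymbol\delta_0,0,0)$ is the orthogonal sum
\[
\sum_{\nu=0}^n\kappa\,a^\nu\,\alpha_\nu\;\boldsymbol\delta_{n-\nu}\,\mathsf J^{n-\nu}\mathbf e_1\,.
\]
We take $n=2\,\kappa^4$. For $\nu\le\kappa^2$, we have $a^\nu\ge c$ and $|\mathsf J^{n-\nu}\mathbf e_1|\ge c\,\kappa$. Therefore
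\[
\|T^{n+2}\|^2\ge c\,\kappa^4\sum_{\nu\le\kappa^2}\frac1{\nu+1}\ge c\,\kappa^4\log\kappa\ge c\,K^4\log2K\,.
\]
By \eqref{eq:main}, $K$ tends to infinity with $\kappa$. The proof of Theorem~\ref{thm:main} is complete. \qed

\end{document}
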